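\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\labelenumi{(\theenumi)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
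\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Ld}{\operatorname{Ld}}

\title{Symmetry breaking operators on Dolbeault cohomology:\\ Kobayashi's localness conjecture and\\ Parseval--Plancherel formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_1\subset G$ be real reductive groups acting on flag domains $D_1\subset D$ that share a maximal compact cycle of dimension $s$. Kobayashi conjectured that every continuous $G_1$-intertwining operator $H^s(D,\cV)\to H^s(D_1,\cW)$ comes from a holomorphic differential operator that extends to the flag varieties. We prove this when both bundles are in the weakly good range, and we show that it is false if either hypothesis is dropped. For unitary representations in the good range, and when the normal bundle is completely reducible, we construct all these operators and prove a Parseval--Plancherel formula. On each multiplicity space, the determinant of its coefficient matrix is an explicit product of linear factors. This applies to every discrete series representation of a simple linear group whose restriction to a non-compact symmetric subgroup is discretely decomposable.
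\end{abstract}

\tableofcontents

\section{Introduction}

Our aim is to extend the theory of symmetry breaking operators from holomorphic discrete series representations to the representations realized on the Dolbeault cohomology of flag domains.

Let $G$ be a connected linear real reductive group with Cartan involution $\vartheta$ and maximal compact subgroup $K$. German letters denote \emph{complexified} Lie algebras, and $\fg=\fk\oplus\fp$ is the Cartan decomposition. An element $Z\in\sqrt{-1}\Lie(K)$ splits $\fg=\fu^+\oplus\fl\oplus\fu^-$ according to the signs of the eigenvalues of $\ad Z$. Let $L$ be its centralizer in $G$, and let $Q\subset G^\BC$ be the parabolic subgroup with Lie algebra $\fq=\fl\oplus\fu^-$. The flag domain $D=G/L$ is open in $G^\BC/Q$. It contains the compact cycle $Y=K/(L\cap K)$, whose complex dimension we call $s$. For a finite-dimensional rational representation $V$ of $Q$, let $\cV$ be the sheaf of holomorphic sections of the homogeneous bundle whose fiber is the dual $V^\vee$. The representation $H^s(D,\cV)$ globalizes a Zuckerman derived functor module. All discrete series representations arise in this way, and the holomorphic ones arise with $s=0$.

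Now let $G_1\subset G$ be a connected $\vartheta$-stable reductive subgroup. Its data carry the subscript $1$. Throughout we assume
\begin{equation}\label{A}
Z\in\fg_1,\qquad \fu^+\cap\fk\subset\fg_1 .
\end{equation}
Then $D_1=G_1/L_1$ is a complex submanifold of $D$ with the same cycle $Y$. For example, take $G=SO_0(p,q)$ with $p\ge3$ and $L=SO(2)\times SO_0(p-2,q)$. Then $D$ is open in the quadric of $\BP^{p+q-1}$, $Y$ is the quadric of $\BP^{p-1}$, and \eqref{A} holds for $G_1=SO_0(p,q')\times SO(q-q')$.

A continuous $G_1$-homomorphism
\begin{equation}\label{SBO}
T\colon H^s(D,\cV)\longrightarrow H^s(D_1,\cW)
\end{equation}
is called a symmetry breaking operator. For bounded symmetric domains, Kobayashi and Pevzner \cite{KP} proved that $T$ is always a differential operator (localness) and that it extends to the flag varieties (extension). Nakahama \cite{N1,N3} wrote down large families of these operators. In \cite{N2} he found the Parseval--Plancherel formula for holomorphic discrete series of scalar type and symmetric subgroups.

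For $s>0$, branching laws were obtained or estimated by Kobayashi \cite{K1}, Gross--Wallach \cite{GW2}, Duflo--Vargas \cite{DV} and Oshima \cite{O}, but much less is known about the operators. \O rsted and Vargas \cite{OV1} proved that, for admissible restrictions of discrete series, they are differential operators in a different model, on $G/K$. Their recent paper \cite{OV2} treats mainly the holomorphic case. Kobayashi \cite[Section 7.5]{K2} conjectured that localness and extension hold for \eqref{SBO}, with arbitrary $V$ and $W$, whenever $Z$ lies in an ideal of $\fk$ contained in $\fk_1$. This condition implies \eqref{A}. Our first result decides the conjecture and proves it in the standard range of cohomological induction.

\begin{theoremA}
If the composition factors of $V$ and $W$ are weakly good, then every operator \eqref{SBO} is induced by a $G_1^\BC$-equivariant holomorphic differential operator along $G_1^\BC/Q_1\hookrightarrow G^\BC/Q$. Neither hypothesis can be dropped, and so the conjecture is false for arbitrary $V$ and $W$.
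\end{theoremA}

Here $L$ may be non-compact, the pair need not be symmetric, and the representations need not be unitary. For a class of domains that includes the twistor spaces of quaternionic discrete series, we also prove localness beyond the weakly good range (Theorem \ref{thm_all}).

For the second result, write $V[\xi]$ and $W[\eta]$ for the irreducible representations of $L$ and $L_1$ whose generalized Verma modules have infinitesimal characters $\xi$ and $\eta$. Let $\fu_2^+=\fu^+\cap\fg_1^\perp$. Let $m(\xi,\eta)$ be the multiplicity of $W[\eta]$ in $S(\fu_2^+)\otimes V[\xi]$, extended antisymmetrically under the Weyl groups of $\fl$ and $\fl_1$.

\begin{theoremB}
Suppose that $[\fu_1^+,\fu_2^+]=0$ and that $V[\xi]$ is unitary and good. For each good $W[\eta]$, the space of operators \eqref{SBO} has an explicit basis $\cF_{\eta,i}$, $1\le i\le m(\xi,\eta)$. The invariant norms satisfy
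\[ \|f\|^2=\sum_\eta\sum_{i,j}C(\xi,\eta)_{ij}\,\langle\cF_{\eta,j}f,\cF_{\eta,i}f\rangle , \]
where the matrices $C(\xi,\eta)$ are positive definite and
\begin{equation}\label{det}
\det C(\xi,\eta)=\prod_{n\ge1}
\frac{\displaystyle\prod_{\beta\in\Delta(\fu_1^+)}\biggl(\frac{(\eta-\frac n2\beta\,|\,\beta)}{\beta(Z)}\biggr)^{m(\xi,\,\eta-n\beta)}}
{\displaystyle\prod_{\alpha\in\Delta(\fu^+)}\biggl(\frac{(\xi+\frac n2\alpha\,|\,\alpha)}{\alpha(Z)}\biggr)^{m(\xi+n\alpha,\,\eta)}} .
\end{equation}
\end{theoremB}

The product is finite. Thus branching multiplicities determine the Parseval--Plancherel constant of every summand of multiplicity one. This explains why the constants of \cite{N2,N3} split into linear factors. For higher multiplicity, the entries of $C(\xi,\eta)$ are given by a finite computation, and it is the determinant that we obtain in closed form. Theorem B covers vector-valued holomorphic discrete series and non-symmetric subgroups. By Proposition \ref{prop_ds}, it also covers all discretely decomposable restrictions of discrete series of simple groups to non-compact symmetric subgroups.

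Several ideas come from earlier work. Gross and Wallach \cite{GW2} used a normal subgroup common to $K$ and $K_1$ to reduce branching laws to generalized Verma modules. Singular vectors were constructed with central elements by Milev and Somberg \cite{MS}, among others. Formula \eqref{det} rests on Jantzen's determinant formula \cite{J1}. Comparing determinants on the two sides of a decomposition goes back to Jantzen \cite{J2} and to Kac--Wakimoto \cite{KW}.

Section \ref{sec_prelim} collects what we need on generalized Verma modules and Dolbeault cohomology. Theorem A is proved in Section \ref{sec_general}, and Theorem B in Section \ref{sec_normal}. Section \ref{sec_ds} treats discrete series and evaluates \eqref{det} in two examples.

\section{Preliminaries}\label{sec_prelim}

The groups $G_1\subset G$ are the identity components of real forms of connected complex reductive groups $G_1^\BC\subset G^\BC$. We write $X\mapsto\overline X$ for the conjugation of $\fg$. We fix a $\vartheta$-invariant and $\fg$-invariant form $(\cdot|\cdot)$ that is negative definite on the compact real form, and we use its restriction for $\fg_1$. Put $\fu_K^\pm=\fu^\pm\cap\fk$. By \eqref{A}, $K_1$ is transitive on $Y$, and
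\begin{equation}\label{commute}
\fu^+=\fu_1^+\oplus\fu_2^+,\qquad \fu_2^+\subset\fp,\qquad [\fu_1^+\cap\fp,\fu_2^+]\subset\fu_K^+\cap\fg_1^\perp=0 .
\end{equation}
Choose Cartan subalgebras $\fh_1\subset\fh$ of $\fl_1\subset\fl$ that are stable under $\vartheta$ and conjugation, with $\fh_1$ maximally compact. Choose positive systems containing $\Delta(\fu_1^+)$ and $\Delta(\fu^+)$, the first one $\vartheta$-stable.

\subsection{Generalized Verma modules}

Let $V[\xi]$ be the irreducible $\fl$-module with highest weight $\xi-\rho_\fl+\rho(\fu^+)$, on which $\fu^-$ acts by zero. It is \emph{good} if $(\xi|\alpha)>0$ for all $\alpha\in\Delta(\fu^+)$, and \emph{weakly good} if $(\xi|\alpha)\ge0$ for all these $\alpha$. As virtual modules we put $V[w\xi]=\det(w)V[\xi]$ for $w$ in the Weyl group of $\fl$, and $V[\xi]=0$ if $\xi$ is singular for $\fl$. The same conventions apply to the $\fl_1$-modules $W[\eta]$. Put
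\[ M(V)=U(\fg)\otimes_{U(\fq)}V,\qquad M_1(W)=U(\fg_1)\otimes_{U(\fq_1)}W . \]
The modules $M[\xi]=M(V[\xi])$ and $M_1[\eta]=M_1(W[\eta])$ have infinitesimal characters $\xi$ and $\eta$.

\begin{lemma}\label{lem_split}
\begin{enumerate}
\item Let $V[\xi]$ be weakly good. If $V[\xi']$ occurs in $\fu^+M[\xi]$, then $|\xi'|>|\xi|$. In particular $M[\xi]$ is irreducible.
\item Suppose that an $\fl$-semisimple $\fg$-module has an exhaustive increasing filtration whose quotients are weakly good modules $M[\xi]$. Then it is their direct sum.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\xi'=\xi+\gamma$, where $\gamma\neq0$ is a sum of roots of $\fu^+$. Hence $|\xi'|^2-|\xi|^2=2(\xi|\gamma)+|\gamma|^2>0$, and the Casimir element excludes singular vectors.

(2) Distinct weakly good $\xi$ are dominant, and so give distinct infinitesimal characters. We may therefore assume that only one $\xi$ occurs. Then the lowest eigenspace of $Z$ is a sum of copies of $V[\xi]$ killed by $\fu^-$, and it gives the splitting.
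\end{proof}

\subsection{Dolbeault cohomology representations}

We use the following known results.

\begin{theorem}\label{thm_known}
\begin{enumerate}
\item \textup{(\cite{W}).} $H^s(D,\cV)$ is an admissible Fr\'echet representation. It is the maximal globalization of the corresponding Zuckerman module.
\item \textup{(\cite{SW}).} Coherent sheaves on $D$ have no cohomology above degree $s$. Hence $H^s(D,\cdot)$ preserves surjections of coherent sheaves.
\item \textup{(\cite[Theorems 8.2, 9.1, 10.44]{KV}).} Let $V$ be irreducible and weakly good. Then $H^s(D,\cV)$ is irreducible or zero. If it is non-zero, then so is its bottom layer $H^s(Y,\cV|_Y)$. If $V$ is good, it is non-zero, and it is unitarizable when $V$ is unitary for $L$.
\item \textup{(\cite[Theorem 5.35]{KV}).} For irreducible $V$, the $K$-multiplicities of $H^s(D,\cV)$ are at most those of $\bigoplus_nH^s\bigl(Y,\cO_Y((S^n(\fu^+\cap\fp)\otimes V)^\vee)\bigr)$, where $\fu_K^-$ acts by zero on the fibers.
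\end{enumerate}
\end{theorem}

Let $\Pi(V)$ be the $(\fg,K)$-module of $K$-finite continuous linear functionals on $H^s(D,\cV)$. Define $\Pi_1(W)$ in the same way.

\subsection{Restriction to subgroups}

A local section $f$ of $\cV$ is a $V^\vee$-valued function on an open subset of $G^\BC$. For $x=A\otimes v\in M(V)$ put $f[x]=\langle R(A)f,v\rangle$, where $R$ denotes right differentiation. Each $u\in\Hom_{\fg_1}(M_1(W),M(V))$ defines a $G_1^\BC$-equivariant holomorphic differential operator on the flag varieties by
\[ (\cF_uf)[y]=f[u(y)]\big|_{G_1^\BC}\qquad(y\in M_1(W)). \]
Every $G_1$-equivariant holomorphic differential operator along $D_1\hookrightarrow D$ has this form \cite{KP}. We also write $\cF_u$ for the induced map on $H^s$.

By the Poincar\'e--Birkhoff--Witt theorem, $M[\xi]$ has an exhaustive increasing filtration by $\fg_1$-submodules with quotients $M_1[\eta]$, each occurring $m(\xi,\eta)$ times. These $\eta$ need not be weakly good, but they satisfy the following inequalities.

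\begin{lemma}\label{lem_ineq}
Let $V[\xi]$ be weakly good, and let $W[\eta]$ be a constituent of $S(\fu_2^+)\otimes V[\xi]$. Suppose that the root vector $X$ of $\beta\in\Delta(\fu_1^+)$ commutes with $\fu_2^+$. Then $(\eta|\beta)\ge0$. The inequality is strict if $V[\xi]$ is good.
\end{lemma}

\begin{proof}
The coroot $H=\beta^\vee\in\fh$ is a positive multiple of $[X,-\vartheta\overline X]$. Expand $X$ in root vectors of $\fg$ and take the $\fh$-component of this bracket. It follows that $H$ is a non-zero combination of coroots $\alpha^\vee$, $\alpha\in\Delta(\fu^+)$, with non-negative coefficients. The Weyl group of $\fl$ preserves $\Delta(\fu^+)$, so $(w\xi)(H)\ge0$ for all its elements $w$, with strict inequality in the good case.

Since $X$ kills $\fu_2^+$, the eigenvalues of $H$ on $\fu_2^+$ are non-negative. In particular $\rho(\fu_1^+)(H)\le\rho(\fu^+)(H)$. Let $a$ be the least eigenvalue of $H$ on $V[\xi]$, and let $r=\frac14\sum_{\gamma\in\Delta(\fl)}|\gamma(H)|$. As $\fl_1\subset\fl$, we have $\rho_{\fl_1}(H)\ge-r$. Hence
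\[ \eta(H)\ge a-r-\rho(\fu^+)(H)=(w\xi)(H), \]
where $w$ is chosen so that $w^{-1}H$ is antidominant for $\fl$.
\end{proof}

\section{General case}\label{sec_general}

In this section we assume only \eqref{A}.

\subsection{Definition of the functionals $\Lambda(\varphi)$}

Write $Y=K_1^\BC/Q_K$, and let $\delta$ be the character of $Q_K$ on $\bigwedge^sT_oY$. For a rational $Q_K$-module $E$, let $\Gamma(E)$ be the space of regular maps $\varphi\colon K_1^\BC\to E$ with
\[ \varphi(kq)=\delta(q)\,q^{-1}\varphi(k)\qquad(q\in Q_K). \]
These are the holomorphic $s$-forms on $Y$ with values in the bundle defined by $E$. For $M=M(V)$, the space $\Gamma(M)$ is a $K$-module. It is also a $\fg$-module under
\[ (A\varphi)(k)=(\Ad(k^{-1})A)\varphi(k). \]

Each $\varphi\in\Gamma(M)$ gives a holomorphic differential operator from $\cV$ to the canonical sheaf $\omega_Y$, namely $f\mapsto\bigl(k\mapsto f[\varphi(k)](k)\bigr)$. It induces a functional
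\[ \Lambda(\varphi)\colon H^s(D,\cV)\longrightarrow H^s(Y,\omega_Y)=\BC . \]
The map $\Lambda\colon\Gamma(M)\to\Pi(V)$ commutes with $K$. It also commutes with $\fg$, because $(Af)[x](k)=-f[(\Ad(k^{-1})A)x](k)$. It is injective on $\Gamma(V)$, by Serre duality on $Y$ and Theorem \ref{thm_known}\,(2). If $\Lambda_1$ is the corresponding map for $G_1$, then the transpose of $\cF_u$ satisfies
\begin{equation}\label{natural}
{}^t\cF_u\,\Lambda_1(\varphi)=\Lambda(u\circ\varphi).
\end{equation}

For a $Q_K$-module $\tau$ put $N(\tau)=U(\fk_1)\otimes_{U(\fq\cap\fk_1)}\tau$. For an irreducible $K_1$-module $F$ put $\tau_F=(F/\fu_K^-F)\otimes\delta$. This module is irreducible and good for $\fk_1$, and $\Gamma(\tau_F)=F$ by the Borel--Weil theorem. Let $M^0$ be the subspace of $M$ killed by $\fu_K^-$.

\begin{lemma}\label{lem_Gamma}
\begin{enumerate}
\item The $F$-isotypic part of $\Gamma(M^0)$ is $F\otimes\Hom_{L_1\cap K}(\tau_F,M^0)$. There is a decomposition $\Gamma(M)=\Gamma(M^0)\oplus\Gamma'(M)$, compatible with $\fk_1$-submodules of $M$, such that $\Lambda$ vanishes on $\Gamma'(M)$.
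\item If a $\fk_1$-homomorphism $u\colon N(\tau_F)\to M$ has a left inverse, then $\Lambda(u\circ\varphi)\ne0$ for all non-zero $\varphi\in\Gamma(\tau_F)$.
\item If $V$ is irreducible and weakly good, then $\Lambda$ is surjective.
\item If $\Lambda$ is surjective, then every $K_1$-finite continuous functional on $H^s(D,\cV)$ lies in $\Pi(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Frobenius reciprocity gives
\[ \Hom_{K_1}(F,\Gamma(M))=\Hom_{Q_K}(F\otimes\delta,M)=\Hom_{\fk_1}(N(F\otimes\delta),M). \]
A map takes $F\otimes\delta$ into $M^0$ exactly when it factors through $\tau_F$. This proves the first claim.

Let $\mu$ be the highest weight of $F$, and let $c_F$ be the eigenvalue on $F$ of the Casimir element $\Omega_K$ of $\fk_1$. Then $\Omega_K$ acts on $N(\tau_F)$ by $c_F$. The kernel of $N(F\otimes\delta)\to N(\tau_F)$ is filtered by modules with infinitesimal characters $\nu+\rho_{\fk_1}$, where $\nu\ne\mu$ is a weight of $F$. On these modules $\Omega_K$ acts by real numbers less than $c_F$. So the kernel has a canonical complement. Define $\Gamma'(M)$ by the maps that vanish on this complement.

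If $\varphi\in\Gamma'(M)$ has type $F$, then its values lie in generalized eigenspaces of $\Omega_K$ for eigenvalues less than $c_F$. Thus $P(\Omega_K)\varphi=0$ in the $\fg$-module $\Gamma(M)$, for a polynomial $P$ with $P(c_F)\ne0$. It follows that $P(c_F)\Lambda(\varphi)=0$.

(2) For a $(\fk_1,Q_K)$-module $E$, let $\cS(E)$ be the sheaf on $Y$ of $(\fk_1,Q_K)$-maps from $E$ to the local holomorphic functions on $K_1^\BC$. The functor $\cS$ is contravariant and left exact, and $\cS(N(\tau))=\cO_Y(\tau^\vee)$.

Let $\cI$ be the ideal sheaf of $Y$ in $D$, and let $M_n=U(\fk_1)U_n(\fg)V$. Then $M_n/M_{n-1}=N(S^n(\fg/(\fk_1+\fq))\otimes V)$, so $\cS(M_n/M_{n-1})=\cI^n\cV/\cI^{n+1}\cV$. By induction on $n$, the map $f\mapsto f[\,\cdot\,]$ identifies $\cV/\cI^{n+1}\cV$ with $\cS(M_n)$. Choose $n$ with $u(\tau_F)\subset M_n$, and consider
\[ H^s(D,\cV)\longrightarrow H^s(Y,\cS(M_n))\xrightarrow{\ \cS(u)\ }H^s(Y,\cO_Y(\tau_F^\vee))=\Gamma(\tau_F)^\vee . \]
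The first map is onto by Theorem \ref{thm_known}\,(2), and the second has a right inverse. The transpose of the composite is $\varphi\mapsto\Lambda(u\circ\varphi)$, which is therefore injective.

(3) Suppose $\Pi(V)\ne0$. By Theorem \ref{thm_known}\,(3), it is irreducible and $\Gamma(V)\ne0$. So the image of $\Lambda$ is a non-zero submodule.

(4) Each $\tau_F$ occurs finitely often in $M$, because the eigenspaces of $Z$ have finite dimension. By (1), each $K_1$-type occurs in only finitely many $K$-types of $H^s(D,\cV)$. The claim follows.
\end{proof}

\subsection{Results on localness}

\begin{theorem}\label{thm_local}
If the composition factors of $V$ and $W$ are weakly good, then the map
\begin{equation}\label{map}
\Hom_{\fg_1}(M_1(W),M(V))\longrightarrow\Hom_{G_1}\bigl(H^s(D,\cV),H^s(D_1,\cW)\bigr),\qquad u\mapsto\cF_u,
\end{equation}
is surjective.
\end{theorem}

The key step shows that, at the right infinitesimal character, a vector that is singular for $\fk_1$ is already singular for $\fg_1$. Let $M_\eta$ be the summand of $M=M(V)$ on which the center of $U(\fg_1)$ has generalized infinitesimal character $\eta$.

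\begin{proposition}\label{prop_key}
Let $V=V[\xi]$ and $W=W[\eta]$ be weakly good, and let $\tau$ be an $(L_1\cap K)$-type of $W$. Then every $v\in M_\eta\cap M^0$ of type $\tau$ lies in $\sum_uu(W)$, where $u$ runs over $\Hom_{\fg_1}(M_1(W),M)$.
\end{proposition}

\begin{proof}
Let $\fa$ be the centralizer of $\fu_2^+$ in $\fu_1^+$. It is a $\vartheta$-stable ideal of $\fl_1\oplus\fu_1^+$. By \eqref{commute} we have $\fu_1^+=\fa+\fu_K^+$. Define $Z'\in\fh_1\cap[\fg_1,\fg_1]$ by giving it the value $1$ on the simple roots that occur in $\fa$, and $0$ on the other simple roots. Then $Z'$ is central in $\fl_1$ and lies in $\sqrt{-1}\Lie(K_1)$. Let $\fg_1=\fv^+\oplus\fl'\oplus\fv^-$ be the decomposition defined by $Z'$. As $\fa$ is an ideal, $\fv^+\subset\fa$.

The quotient $\fu_1^+/[\fu_1^+,\fu_1^+]$ is a sum of inequivalent irreducible $\fl_1$-modules, whose lowest weights are the simple roots in $\Delta(\fu_1^+)$. So $\fv^+$ and $\fa$ have the same image in it. Hence $\fv^+$ and $\fu_K^+$ generate $\fu_1^+$. By conjugation,
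\begin{equation}\label{generate}
\fv^-\text{ and }\fu_K^-\text{ generate }\fu_1^- .
\end{equation}

The module $M_\eta$ is filtered by modules $M_1[\eta']$, where $W[\eta']$ occurs in $S(\fu_2^+)\otimes V$ and $\eta'$ is conjugate to $\eta$. By Lemma \ref{lem_ineq}, $\eta'$ is non-negative on $\Delta(\fv^+)$. Choose $w$ in the Weyl group of $\fl'$ such that $w\eta'$ is dominant for $\fl'$. Since $w$ preserves $\Delta(\fv^+)$, the weight $w\eta'$ is dominant for $\fg_1$, and so equals $\eta$. Therefore $\eta'(Z')=\eta(Z')$.

It follows that no eigenvalue of $Z'$ on $M_\eta$ is smaller than its eigenvalue on $W$. Since $Z'\in\fl_1\cap\fk$, the latter is also its eigenvalue on $v$. Hence $\fv^-v=0$, and \eqref{generate} gives $\fu_1^-v=0$.

Let $W[\eta'']$ be a constituent of $U(\fl_1)v$. It is killed by $\fu_1^-$, so $\eta''$ is conjugate to $\eta$. Hence $\eta-\eta''$ is a non-negative combination of simple roots. Also $\eta''(Z)=\eta(Z)$, so only simple roots of $\fl_1$ are involved. Since $\eta+\eta''$ is strictly dominant for $\fl_1$ and $(\eta-\eta''|\eta+\eta'')=0$, we get $\eta''=\eta$. Thus $U(\fl_1)v$ is a sum of copies of $W$ killed by $\fu_1^-$, as required.
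\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
By Lemma \ref{lem_split}\,(2), $M(V)$ and $M_1(W)$ are direct sums of the modules induced from the composition factors. These splittings give isomorphisms of sheaves by equivariant differential operators. So we may assume that $V=V[\xi]$ and $W=W[\eta]$.

Let $T\ne0$ be a symmetry breaking operator. Then $\Pi_1(W)$ is irreducible with infinitesimal character $\eta$, and $\Gamma(W)\ne0$. Choose an irreducible $K_1$-submodule $F\subset\Gamma(W)$. Then $\tau_F$ occurs in $W$, and $\Lambda_1(F)$ generates $\Pi_1(W)$.

By Lemma \ref{lem_Gamma}\,(3),\,(4), the transpose ${}^tT$ maps $\Pi_1(W)$ into $\Pi(V)=\Lambda(\Gamma(M))$. The center of $U(\fg_1)$ acts on $\Gamma(M)$ through its action on $M$. With Lemma \ref{lem_Gamma}\,(1), this gives
\[ {}^tT\,\Lambda_1(F)\subset\Lambda(\Gamma(M_\eta))=\Lambda(\Gamma(M_\eta\cap M^0)). \]
The elements of type $F$ in $\Gamma(M_\eta\cap M^0)$ take values of type $\tau_F$. Let $u_1,\dots,u_m$ be a basis of $\Hom_{\fg_1}(M_1(W),M)$. By Proposition \ref{prop_key} and \eqref{natural}, ${}^tT\Lambda_1(F)$ lies in the image of
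\[ ({}^t\cF_{u_1},\dots,{}^t\cF_{u_m})\colon\Pi_1(W)^{\oplus m}\longrightarrow\Pi(V). \]
Hence so does ${}^tT\,\Pi_1(W)$. The source of this map is semisimple, so ${}^tT$ lifts through it. Schur's lemma now gives ${}^tT=\sum c_i\,{}^t\cF_{u_i}$ on $\Pi_1(W)$. Since $\Pi_1(W)$ separates the points of $H^s(D_1,\cW)$, we conclude that $T=\sum c_i\cF_{u_i}$.
\end{proof}

The next two examples complete the proof of Theorem A. In both, $Z\in\mathfrak{so}(4,\BC)$ has eigenvalues $1,-1,0,0$, and $SO(4)\subset K_1$ is normal in $K$, as the conjecture requires. The flag varieties are quadrics, $Y=\BP^1\times\BP^1$, and $s=2$. The character $\BC_\nu$ with highest weight $(\nu,0,\dots,0)$ gives the sheaf $\cO(-\nu)$. We have $H^1(Y,\cO_Y(-j))=0$ for all $j$. The space $H^2(Y,\cO_Y(-j))$ is zero for $j<2$, and for $j\ge2$ it is the space of spherical harmonics of degree $j-2$.

\begin{example}[$W$ is good, $V$ is not weakly good]
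Let $(G,G_1)=(SO_0(4,1),SO(4))$, $V=\BC_0$ and $W=\BC_2$. Here $D_1=Y$ and $\cI^n/\cI^{n+1}=\cO_Y(-n)$. By Theorem \ref{thm_known}\,(2), the $G_1$-homomorphism
\[ H^2(D,\cO)\longrightarrow H^2(Y,\cO/\cI^3)\simeq H^2(Y,\cO_Y(-2))=\BC \]
is non-zero. On the other hand, $M(V)=\BC[x_1,x_2,x_3]$, where $x_1,x_2$ span $\fu_1^+$. The algebra $\fu_1^-$ acts by the operators $x_j\sum_i\partial_i^2-2\sum_ix_i\partial_i\partial_j$ for $j=1,2$. A vector of $L_1$-type $W$ has the form $a(x_1^2+x_2^2)+bx_3^2$, and these operators send it to $2bx_j$. So it is singular only if $b=0$. Every equivariant differential operator $\cO\to\cO_Y(-2)$ is therefore tangential to $Y$. On cohomology it factors through $H^2(Y,\cO_Y)=0$. Hence \eqref{map} is not surjective.
\end{example}

\begin{example}[$V$ is weakly good, $W$ is not]
Let $G=G_1=SO_0(4,1)$, $V=\BC_2$ and $W=\BC_1$, so that $\xi=(\frac12,\frac12)$ and $\eta=(-\frac12,\frac12)$. By Theorem \ref{thm_known}\,(2),\,(4), the $K$-types of both $H^2(D,\cO(-2))$ and $H^2(D,\cO(-1))$ are the spherical harmonics of all degrees, each occurring once. The first representation is irreducible. An irreducible spherical module of $SO_0(4,1)$ is determined by its infinitesimal character, so the first is a composition factor of the second. Hence their $(\fg,K)$-modules are isomorphic, and so are their maximal globalizations. But $\Hom_\fg(M(W),M(V))=0$, because all eigenvalues of $Z$ on $M(V)$ are at least $2$.

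Compose this isomorphism with the restriction map on $H^2(\,\cdot\,,\cO(-2))$ from the flag domain of $SO_0(4,2)$. That map is non-zero, since further restriction to $Y$ is onto. So the conjecture also fails for the pair $(SO_0(4,2),SO_0(4,1))$.
\end{example}

\section{Case of completely reducible normal bundles}\label{sec_normal}

In this section $V=V[\xi]$ is good and unitary, $M=M(V)$, and we assume
\begin{equation}\label{N}
[\fu_1^+,\fu_2^+]=0 .
\end{equation}
This condition says that $\fu_1^-$ acts by zero on the normal space of $D_1$ in $D$.

\subsection{Definition of the operators $\cF_{\eta,i}$ and the matrices $C(\xi,\eta)$}

The Shapovalov form on $M$ is the Hermitian form that extends the inner product of $V$ and satisfies $\langle Ax,y\rangle=-\langle x,\overline Ay\rangle$ for $A\in\fg$. It is non-degenerate by Lemma \ref{lem_split}. The Fischer form on $S(\fu^+)\otimes V$ makes different degrees orthogonal, and is given by
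\[ \langle X_1\cdots X_nv,\,X'_1\cdots X'_nv'\rangle_F=\langle v,v'\rangle\sum_{\pi\in\mathfrak S_n}\prod_{i=1}^n\bigl([Z,X_i]\bigm|\overline{X'_{\pi(i)}}\bigr). \]
It is non-degenerate and $L$-invariant. It is positive definite on $E=S(\fu_2^+)\otimes V$, because $\fu_2^+\subset\fp$. So the constituents $W[\eta]$ of $E$ are unitary. They are good by Lemma \ref{lem_ineq}, and Lemma \ref{lem_split} gives
\begin{equation}\label{decomp}
M\simeq\bigoplus_\eta M_1[\eta]^{\oplus m(\xi,\eta)},\qquad M=M^{\fu_1^-}\oplus\fu_1^+M .
\end{equation}

Let $\sym\colon S(\fu^+)\otimes V\to M$ be the symmetrization map. For $b\in E$, let $\tilde b$ be the component of $\sym b$ in $M^{\fu_1^-}$. Then $b\mapsto\tilde b$ is an isomorphism from $E$ onto $M^{\fu_1^-}$. Let $\Omega$ be the Casimir element of $\fg_1$, shifted so that it acts on $M_1[\eta]$ by $|\eta|^2$. If $b$ has type $W[\eta]$, then Lemma \ref{lem_split}\,(1) gives
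\begin{equation}\label{explicit}
\tilde b=\prod_{\eta'}\frac{\Omega-|\eta'|^2}{|\eta|^2-|\eta'|^2}\,\sym b .
\end{equation}
Here $W[\eta']$ runs over the finitely many types in $E$ with $\eta'(Z)<\eta(Z)$ and $|\eta'|<|\eta|$.

Choose $L_1$-embeddings $b_i\colon W[\eta]\to E$, $1\le i\le m(\xi,\eta)$, that are isometric for the Fischer form and have orthogonal images. Let $u_i\colon M_1[\eta]\to M$ extend $w\mapsto\widetilde{b_i(w)}$, and put $\cF_{\eta,i}=\cF_{u_i}$. Define matrices $B(\xi,\eta)$ and $C(\xi,\eta)$ by
\begin{equation}\label{Gram}
\langle u_ix,u_jy\rangle=B(\xi,\eta)_{ij}\langle x,y\rangle\quad(x,y\in M_1[\eta]),\qquad C(\xi,\eta)=B(\xi,\eta)^{-1}.
\end{equation}
The inverse exists because the second decomposition in \eqref{decomp} is orthogonal.

\subsection{Results on invariant inner products}

\begin{theorem}\label{thm_inner}
\begin{enumerate}
\item There is an invariant positive definite inner product on $\Pi(V)$ such that
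\[ \langle\Lambda(\varphi),\Lambda(\psi)\rangle=\int_{K_1}\langle\varphi(k),\psi(k)\rangle\,dk\qquad(\varphi,\psi\in\Gamma(M^0)). \]
The same holds for each $\Pi_1(W[\eta])$.
\item For $x,y\in\Pi_1(W[\eta])$ we have $\langle{}^t\cF_{\eta,i}x,{}^t\cF_{\eta,j}y\rangle=B(\xi,\eta)_{ij}\langle x,y\rangle$. In particular $C(\xi,\eta)$ is positive definite.
\item The determinant of $C(\xi,\eta)$ is given by \eqref{det}.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The integral defines a Hermitian form on $\Gamma(M)$ that is invariant under $K_1$ and under the action of $\fg$. The subspaces $\Gamma(M^0)$ and $\Gamma'(M)$ are orthogonal. Indeed, their elements of a common type $F$ take values in generalized eigenspaces of the self-adjoint operator $\Omega_K$ for distinct real eigenvalues.

Let $u\colon N(\tau_F)\to M$ be a $\fk_1$-homomorphism with $\Lambda(u\circ\Gamma(\tau_F))=0$. Suppose that $u(\tau_F)$ is not orthogonal to $u'(\tau_F)$ for some $\fk_1$-homomorphism $u'\colon N(\tau_F)\to M$. Since $N(\tau_F)$ is irreducible, its Shapovalov form is non-degenerate, and so $u'$ has an adjoint. A multiple of this adjoint is a left inverse of $u$, which contradicts Lemma \ref{lem_Gamma}\,(2). Hence $\ker\Lambda$ is orthogonal to $\Gamma(M^0)$.

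The form on $\Gamma(M^0)$ therefore descends to $\Pi(V)=\Lambda(\Gamma(M^0))$, and the displayed formula holds as soon as one of $\varphi,\psi$ lies in $\Gamma(M^0)$. So the descended form is invariant. It is positive on $\Lambda(\Gamma(V))\ne0$. Since $\Pi(V)$ is irreducible and unitarizable, it is positive definite.

(2) The identity follows from (1), \eqref{natural} and \eqref{Gram}. Thus $B(\xi,\eta)$ is positive semidefinite, and it is invertible.

(3) Define an $\fl$-equivariant operator $\mathsf S$ on $S(\fu^+)\otimes V$ by $\langle\sym a,\sym a'\rangle=\langle\mathsf Sa,a'\rangle_F$. For an invertible operator $\mathsf A$ that preserves the $\fh_1$-weight spaces, put $\Ld(\mathsf A)=\sum_\nu\log|\det\mathsf A_\nu|\,e^\nu$. Write $\ell(\zeta,\alpha)=\log|(\zeta|\alpha)/\alpha(Z)|$. We claim that
\begin{equation}\label{Jantzen}
\Ld(\mathsf S)=\ch S(\fu^+)\sum_{n\ge1}\sum_{\alpha\in\Delta(\fu^+)}\ell\bigl(\xi+\tfrac n2\alpha,\alpha\bigr)\ch V[\xi+n\alpha].
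\end{equation}
Jantzen's formula (\cite[Satz 2]{J1}, see also \cite[Theorem 1]{OY}) gives \eqref{Jantzen} up to a constant in each weight. These constants do not change when $\xi$ is replaced by $\xi+\lambda(Z|\cdot)$.

To see that the constants vanish, take $a,a'$ of degrees $p,q$, and commute the lowering operators to the right. Each power of $\lambda$ uses up at least one raising and one lowering operator. So $\langle\sym a,\sym a'\rangle$ is a polynomial in $\lambda$ of degree at most $\min\{p,q\}$. For $p=q$, the coefficient of $\lambda^p$ is $\langle a,a'\rangle_F$. Hence $\det\mathsf S_\nu$ is monic in $\lambda$. Each factor $(\xi+\frac n2\alpha|\alpha)/\alpha(Z)+\lambda$ is monic too. This proves \eqref{Jantzen}.

Let $\mathsf S_1$ be the corresponding operator for $M_1(E)$. It acts on $S(\fu_1^+)\otimes E=S(\fu^+)\otimes V$, and the two Fischer forms on this space agree. Define $\mathsf B$ on $E$ by $\langle\tilde b,\tilde b'\rangle=\langle\mathsf Bb,b'\rangle_F$. Define $\Phi$ by $\sym\Phi(a\otimes b)=\sym(a)\tilde b$. Then
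\[ \Phi^*\,\mathsf S\,\Phi=\mathsf S_1(1\otimes\mathsf B), \]
where $\Phi^*$ is the Fischer adjoint. The passage from $\sym(ab)$ to $\sym(a)\sym(b)$ is unipotent for the filtration by polynomial degree. The passage from $\sym(a)\sym(b)$ to $\sym(a)\tilde b$ is unipotent for the filtration by the $Z$-eigenvalue of $a$, because $\tilde b-\sym b\in\fu_1^+M$. Both are $\fl_1$-equivariant. Hence $\Ld(\mathsf S)=\Ld(\mathsf S_1)+\Ld(1\otimes\mathsf B)$.

Insert \eqref{Jantzen} for $\fg$ and for $\fg_1$, and divide by $\ch S(\fu_1^+)$. With $\eta$ and $\eta'$ running over the types in $E$, we obtain
\begin{align*}
\sum_\eta\log\det B(\xi,\eta)\ch W[\eta]
&=\sum_{n,\alpha}\ell\bigl(\xi+\tfrac n2\alpha,\alpha\bigr)\ch S(\fu_2^+)\ch V[\xi+n\alpha]\\
&\quad-\sum_{\eta'}m(\xi,\eta')\sum_{n,\beta}\ell\bigl(\eta'+\tfrac n2\beta,\beta\bigr)\ch W[\eta'+n\beta].
\end{align*}
All sums are finite in each eigenvalue of $Z$. The coefficient of $\ch W[\eta]$ in the first sum on the right is $\sum_{n,\alpha}m(\xi+n\alpha,\eta)\,\ell(\xi+\frac n2\alpha,\alpha)$.

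A term of the second sum contributes to $\ch W[\eta]$ when $w(\eta'+n\beta)=\eta$ for some $w$ in the Weyl group of $\fl_1$. Put $\beta'=w\beta$. Then $\det(w)\,m(\xi,\eta')=m(\xi,\eta-n\beta')$ and $\ell(\eta'+\frac n2\beta,\beta)=\ell(\eta-\frac n2\beta',\beta')$. Conversely, each $(n,\beta')$ with $m(\xi,\eta-n\beta')\ne0$ arises exactly once. So the coefficient is $\sum_{n,\beta}m(\xi,\eta-n\beta)\,\ell(\eta-\frac n2\beta,\beta)$. All the linear factors that occur are positive, since $\xi$ and the $\eta'$ are good. This proves \eqref{det}.
\end{proof}

\subsection{Results on restriction of $\cH(D,V)$ to subgroups}

Let $\cH(D,V)\subset H^s(D,\cV)$ be the Hilbert space dual to the completion of $\Pi(V)$, and define $\cH(D_1,W)$ in the same way. By Theorem \ref{thm_inner}\,(1), the norm on the bottom layer is dual to the $L^2$-norm of holomorphic forms on $Y$. For a bounded symmetric domain, this is the usual normalization on constant functions.

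\begin{theorem}\label{thm_PP}
For good $W[\eta]$, the operators $\cF_{\eta,i}$ form a basis of the space of symmetry breaking operators \eqref{SBO}. They map $\cH(D,V)$ to $\cH(D_1,W[\eta])$, and
\[ \|f\|^2=\sum_\eta\sum_{i,j=1}^{m(\xi,\eta)}C(\xi,\eta)_{ij}\,\langle\cF_{\eta,j}f,\cF_{\eta,i}f\rangle\qquad(f\in\cH(D,V)). \]
\end{theorem}

\begin{proof}
The operators span by Theorem \ref{thm_local} and \eqref{decomp}. They are independent and bounded by Theorem \ref{thm_inner}\,(2). By \eqref{natural}, \eqref{decomp} and Lemma \ref{lem_Gamma}\,(3), their transposes identify $\Pi(V)$ with $\bigoplus_\eta\BC^{m(\xi,\eta)}\otimes\Pi_1(W[\eta])$. This sum is orthogonal, and the Gram matrix on $\BC^{m(\xi,\eta)}$ is $B(\xi,\eta)$. The dual norm is given by the inverse matrices.
\end{proof}

This completes the proof of Theorem B. For holomorphic discrete series of scalar type and symmetric subgroups, $C(\xi,\eta)$ is the constant $C_{\fp^+,\fp_2^+}(\lambda,\bk)$ of \cite{N2,N3}.

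\section{Discrete series case}\label{sec_ds}

Let $\fg(j)$ be the eigenspace of $\ad Z$ with eigenvalue $j$. In this section we consider the condition
\begin{equation}\label{T}
\fk=\fg(-2)\oplus\fg(0)\oplus\fg(2),\qquad\fp=\fg(-1)\oplus\fg(1).
\end{equation}
It makes $L$ compact. Together with \eqref{A} it implies \eqref{N}. Bounded symmetric domains have $\fg(2)=0$, and the twistor spaces of \cite{GW1} have $\dim\fg(2)=1$.

\subsection{Results on restriction to symmetric subgroups}

\begin{proposition}\label{prop_ds}
Let $G$ be simple, and let $G_1=(G^\sigma)_0$ be a proper non-compact symmetric subgroup. Let $\pi$ be a discrete series representation whose $(\fg,K)$-module is discretely decomposable under $(\fg_1,K_1)$. Then $\pi\simeq\cH(D,V)$ for some $Z$ satisfying \eqref{A} and \eqref{T}, and some good $V$.
\end{proposition}

\begin{proof}
We apply \cite[Setting 2.7, Theorem 2.8]{KO} to the contragredient of $\pi$. Its $(\fg,K)$-module is $A_\fb(\lambda)$ for a $\vartheta$-stable Borel subalgebra $\fb$ such that $\fb\cap\fp$ is $\sigma$-stable. In that setting, the Iwasawa decomposition for $(\fk,\sigma)$ gives $\fk=\fk_1+(\fb\cap\fk)$.

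The sum of $\fb\cap\fp$ and its normalizer in $\fk$ is a $\sigma$-stable parabolic subalgebra $\fl\oplus\fu^+\supset\fb$. The simple roots of $\fl$ are exactly the compact simple roots. Let $Z$ take the value $0$ on these and $1$ on the other simple roots. Then $\sigma Z=Z$, the algebra $\fk$ is the sum of the even $\fg(j)$, and $\fg(1)$ generates $\fu^+$. As $\sigma$ is trivial on $\fk/(\fl\oplus\fu_K^+)$, condition \eqref{A} holds. By induction in stages \cite{KV}, $A_\fb(\lambda)=\Pi(V)$ with $V$ good. It remains to show that $\fg(3)=0$.

Let $\fk'$ be the subalgebra generated by $\fk^{-\sigma}$. It is an ideal of $\fk$ contained in $\fl$. It centralizes $\fg(2)$, since $[\fk^{-\sigma},\fg(2)]\subset\fg(2)^{-\sigma}=0$. The real form of $\fp$ is a faithful irreducible module for $\Lie(K)$. So $\fk'\neq0$, because otherwise $\sigma$ would be $1$ or $\vartheta$. For the same reason, $\fk'$ has no non-zero invariants in $\fp$.

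Let $\fa_\pm$ be the eigenspaces of $\sigma$ in $\fg(1)$. On $\fg(1)/U(\fk')\fa_\pm$ the involution $\sigma$ is a scalar, so $\fk'$ acts trivially there. Hence $\fg(1)=U(\fk')\fa_\pm$. The bracket $\fg(1)\times\fg(1)\to\fg(2)$ is $\fk'$-invariant, and $[\fa_+,\fa_-]\subset\fg(2)^{-\sigma}=0$. Therefore
\[ \fg(2)=[\fa_\pm,\fg(1)]=[\fa_\pm,\fa_\pm]. \]
So $\fg(2)$ commutes with both $\fa_-$ and $\fa_+$, and $\fg(3)=0$.
\end{proof}

\subsection{Results beyond the weakly good range}

The following theorem contains the localness theorem of \cite{KP} for irreducible bundles over linear groups. It also applies to the continuations of the quaternionic discrete series \cite{GW1}, including the reducible ones.

\begin{theorem}\label{thm_all}
Assume \eqref{T}. Let $V$ and $W$ be irreducible, with $H^s(Y,\cV|_Y)\ne0$ and $H^s(Y,\cW|_Y)\ne0$. Then \eqref{map} is bijective.
\end{theorem}

\begin{proof}
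Call an $L_1$-module $\tau$ positive if $\nu(\beta^\vee)\ge0$ for all weights $\nu$ of $\tau\otimes\delta^{-1}$ and all roots $\beta$ of $\fg(2)$. This means that all its constituents have the form $\tau_F$. The modules $V$ and $W$ are positive by hypothesis. Since $\fg(2)$ centralizes $\fu^+$, so are $M=M(V)$ and $M'=M_1(W)$.

Lemma \ref{lem_split} for $\fk_1$ now gives $M=N(M^0)$, and so $M^0\simeq M/\fg(2)M\simeq S(\fg(1))\otimes V$. By Lemma \ref{lem_Gamma}\,(2), $\Lambda$ is injective on $\Gamma(M^0)$. By Theorem \ref{thm_known}\,(4), it maps $\Gamma(M^0)$ onto $\Pi(V)$. The same holds for $M'$. In particular \eqref{map} is injective.

We next show that $\Gamma(W)$ generates $\Pi_1(W)$. Let $\tau_n$ be the part of $M'^0$ of degree $n$, so that $\tau_0=W$. The spaces $\Gamma(\tau_n)$ have no $K_1$-types in common. Consider the action map on $\fp_1\otimes\Gamma(\tau_n)=\Gamma(\fp_1\otimes\tau_n)$. Its component in $\Gamma(\tau_{n+1})$ is induced by the surjections of $Q_K$-modules
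\[ \fp_1\otimes\tau_n\longrightarrow\fg_1(1)\otimes\tau_n\longrightarrow\tau_{n+1}. \]
The second one splits. The first has kernel $\fg_1(-1)\otimes\tau_n$. For a root $\beta$ of $\fg(2)$, the weights of $\fg_1(-1)$ are at least $-1$ on $\beta^\vee$, because $\fg(3)=0$. By Bott's theorem, the bundle of this kernel tensored with $\omega_Y$ has no $H^1$. So the component is surjective, and $\Gamma(W)$ generates.

Now let $T$ be a symmetry breaking operator. By Lemma \ref{lem_Gamma}\,(1),\,(4), there is an $L_1$-map $u\colon W\to M^0$ with ${}^tT\Lambda_1(\varphi)=\Lambda(u\circ\varphi)$ for $\varphi\in\Gamma(W)$. The action map $\fp_1\otimes\Gamma(W)\to\Gamma(M')$ vanishes on the subspace $\Gamma(\fg_1(-1)\otimes W)$. Since ${}^tT$ commutes with $\fp_1$, we get $\Lambda(u'\circ\psi)=0$ for all $\psi$ in this subspace, where
\[ u'\colon\fg_1(-1)\otimes W\longrightarrow M^0,\qquad A\otimes w\longmapsto Au(w). \]
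As $M^0$ is positive and $\Lambda$ is injective on $\Gamma(M^0)$, this forces $u'=0$. Hence $u$ extends to a $\fg_1$-homomorphism $M'\to M$. The maps ${}^tT$ and ${}^t\cF_u$ agree on generators, so $T=\cF_u$.
\end{proof}

\subsection{Examples}

\begin{example}
Let $G=SU(r,r)\times SU(r,r)$, let $G_1$ be the diagonal subgroup, and consider the tensor product of the scalar holomorphic discrete series of weights $\lambda$ and $\mu$. We normalize $(\alpha|\alpha)=2$ for $\fg$. The summands are indexed by partitions $\bk$ of length at most $r$, and their types are twists of $V_\bk\boxtimes V_\bk$.

By \eqref{Jantzen}, the denominator of \eqref{det} is the product of the eigenvalues of $\mathsf S$ on $V_\bk\boxtimes V_\bk$ for the two factors. These are $\prod_{(i,j)\in\bk}(\lambda+j-i)$ and the same product with $\mu$ \cite{FK}. For the roots $\beta_{ii'}$ of $\fu_1^+$, the number $m(\xi,\eta-n\beta_{ii'})$ is $1$ if $i=i'$ and $n$ is a hook length in row $i$ of $\bk$, and is $0$ otherwise. Also $(\eta-\frac n2\beta_{ii}|\beta_{ii})=\frac12(\lambda+\mu+2k_i+1-2i-n)$. Writing $\bk'$ for the conjugate partition, we get
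\[ C(\xi,\eta)=\prod_{(i,j)\in\bk}\frac{\lambda+\mu+k_i-k_j'+j-i}{2(\lambda+j-i)(\mu+j-i)} . \]
This constant was computed by a different method in \cite[Section 8]{N2}.
\end{example}

\begin{example}
Let $(G,G_1)=(G_{2(2)},SU(2,1))$. This pair is not symmetric, and $s=1$. We record a weight by its values $(x,y)$ on the coroots of the long and the short compact root. The first of these coroots is $Z$, and we normalize $|(x,y)|^2=x^2/2+y^2/6$. Then
\[ \Delta(\fu_1^+)=\{(2,0),(1,\pm3)\},\qquad\Delta(\fu_2^+)=\{(1,\pm1)\}. \]
Let $V$ be the character $(2\lambda,0)$ with $\lambda\in\BZ_{\ge3}$, so that $\xi=(2\lambda-3,1)$. The summands of this quaternionic discrete series have multiplicity one. Their parameters are $\eta=(2\lambda-2+p+q,\,p-q)$ with $p,q\in\BZ_{\ge0}$. We write $(a)_n=a(a+1)\cdots(a+n-1)$.

The root $(2,0)$ contributes
\[ \prod_{n=1}^{\min\{p,q\}}\frac{2\lambda-2+p+q-n}{2\lambda-3+n}=\frac{(2\lambda-2)_{p+q}}{(2\lambda-2)_p(2\lambda-2)_q} \]
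to \eqref{det}. In the numerator, the root $(1,3)$ gives $\prod_{1\le n\le p/2}(\lambda-1+p-n)$, and $(1,-3)$ gives the same product with $q$.

For the denominator, let $a(n,h)$ be the number of $(p',q')\in\BZ^2$ with $p'\le p$, $q'\le q$, $p'+q'=n$ and $|p'-q'|\le h$. For $j=1,3$ we have
\[ m(\xi+n(1,j),\eta)=a(n,nj),\qquad m(\xi+n(1,-j),\eta)=-a(n,nj-2). \]
So $\lambda+(n-4)/3$ has exponent $a(n,n)-a(n+1,n-1)=1$ for $1\le n\le p+q$. For the same $n$, the factor $\lambda-1+n$ has exponent
\[ a(n,3n)-a(n+1,3n+1)=1-[2n<p]-[2n<q], \]
where a bracket is $1$ if its condition holds and $0$ otherwise. Finally $\lambda-1$ has exponent $-[0<p]-[0<q]$ from the remaining term. Collecting the factors, we obtain
\[ C(\xi,\eta)=\frac{3^{p+q}\,(\lambda-1)_p\,(\lambda-1)_q\,(2\lambda-2)_{p+q}}{(\lambda)_{p+q}\,(3\lambda-3)_{p+q}\,(2\lambda-2)_p\,(2\lambda-2)_q} . \]
\end{example}

\begin{thebibliography}{99}
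\bibitem{DV} M. Duflo and J. Vargas, Branching laws for square integrable representations, Proc. Japan Acad. Ser. A 86 (2010), 49--54.
\bibitem{FK} J. Faraut and A. Kor\'anyi, Function spaces and reproducing kernels on bounded symmetric domains, J. Funct. Anal. 88 (1990), 64--89.
\bibitem{GW1} B. Gross and N. Wallach, On quaternionic discrete series representations, and their continuations, J. Reine Angew. Math. 481 (1996), 73--123.
\bibitem{GW2} B. Gross and N. Wallach, Restriction of small discrete series representations to symmetric subgroups, Proc. Sympos. Pure Math. 68 (2000), 255--272.
\bibitem{J1} J. C. Jantzen, Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren, Math. Ann. 226 (1977), 53--65.
\bibitem{J2} J. C. Jantzen, Moduln mit einem h\"ochsten Gewicht, Lecture Notes in Math. 750, Springer, 1979.
\bibitem{KW} V. Kac and M. Wakimoto, Unitarizable highest weight representations of the Virasoro, Neveu--Schwarz and Ramond algebras, Lecture Notes in Phys. 261 (1986), 345--371.
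\bibitem{KV} A. Knapp and D. Vogan, Cohomological Induction and Unitary Representations, Princeton Univ. Press, 1995.
\bibitem{K1} T. Kobayashi, Discrete decomposability of the restriction of $A_\fq(\lambda)$ with respect to reductive subgroups and its applications, Invent. Math. 117 (1994), 181--205.
\bibitem{K2} T. Kobayashi, A program for branching problems in the representation theory of real reductive groups, Progr. Math. 312 (2015), 277--322; arXiv:1509.08861.
\bibitem{KO} T. Kobayashi and Y. Oshima, Classification of discretely decomposable $A_\fq(\lambda)$ with respect to reductive symmetric pairs, Adv. Math. 231 (2012), 2013--2047.
\bibitem{KP} T. Kobayashi and M. Pevzner, Differential symmetry breaking operators I, II, Selecta Math. 22 (2016), 801--845, 847--911.
\bibitem{MS} T. Milev and P. Somberg, The branching problem for generalized Verma modules, with application to the pair $(\mathrm{so}(7),\Lie G_2)$, arXiv:1209.3970.
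\bibitem{N1} R. Nakahama, Computation of weighted Bergman inner products on bounded symmetric domains and restriction to subgroups, SIGMA 18 (2022), 033.
\bibitem{N2} R. Nakahama, Computation of weighted Bergman inner products on bounded symmetric domains and Parseval--Plancherel-type formulas under subgroups, SIGMA 19 (2023), 049.
\bibitem{N3} R. Nakahama, Computation of weighted Bergman inner products on bounded symmetric domains and restriction to subgroups II, arXiv:2406.01905.
\bibitem{OV1} B. \O rsted and J. Vargas, Branching problems in reproducing kernel spaces, Duke Math. J. 169 (2020), 3477--3537.
\bibitem{OV2} B. \O rsted and J. Vargas, Symmetry breaking differential operators and discrete series, arXiv:2609.19082.
\bibitem{O} Y. Oshima, On the restriction of Zuckerman's derived functor modules $A_\fq(\lambda)$ to reductive subgroups, Amer. J. Math. 137 (2015), 1099--1138.
\bibitem{OY} Y. Oshima and M. Yamazaki, Determinant formula for parabolic Verma modules of Lie superalgebras, arXiv:1603.06705.
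\bibitem{SW} W. Schmid and J. A. Wolf, A vanishing theorem for open orbits on complex flag manifolds, Proc. Amer. Math. Soc. 92 (1984), 461--464.
\bibitem{W} H.-W. Wong, Dolbeault cohomological realization of Zuckerman modules associated with finite rank representations, J. Funct. Anal. 129 (1995), 428--454.
\end{thebibliography}

\end{document}
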